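\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theoremAlph}{Theorem}
\renewcommand{\thetheoremAlph}{\Alph{theoremAlph}}
\newtheorem{corollaryAlph}[theoremAlph]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Hess}{\mathrm{Hess}}

\begin{document}

\title{Core metrics on fibre bundles over simply-connected manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
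Core metrics are metrics of positive Ricci curvature that can be joined along connected sums. Reiser proved that they lift along a fibre bundle if the base has a core metric and the fibre has an invariant metric that is isotopic to one. We show that the hypothesis on a base of dimension other than four can be replaced by simple connectivity once the fibre has large dimension, and that the isotopy hypothesis can be replaced by simple connectivity of the fibre once the base has large dimension. For sphere bundles the bound is explicit: every linear $S^p$-bundle over every closed, simply-connected $q$-manifold admits a core metric if $p\geq 2q-1$. The proofs rest on removing and attaching handles under positive Bakry--\'Emery Ricci curvature. They also show that every closed, simply-connected manifold of dimension at least five satisfies this curvature condition.
\end{abstract}

\maketitle

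\section{Introduction and Main Results}

We are concerned with the following question.

\begin{question}\label{Q}
What has to be assumed about the base and the fibre of a fibre bundle in order that its total space carries positive Ricci curvature, in a form that survives connected sums?
\end{question}

It is unknown in general whether a connected sum of simply-connected manifolds of positive Ricci curvature admits such a metric again. The main tool for this problem goes back to Perelman \cite{Pe97} and was developed by Burdick \cite{Bu19}.

\begin{definition}
A \emph{core metric} on a closed $n$-manifold is a metric of positive Ricci curvature that contains an isometric copy of a hemisphere of the unit sphere $S^n$.
\end{definition}

Connected sums of manifolds with core metrics have positive Ricci curvature \cite{Bu19}, and even core metrics \cite[Corollary 3.18]{Bu20a}. A manifold with a core metric is simply-connected \cite{La70}. Core metrics exist on spheres and on the simply-connected projective spaces \cite{Pe97,Bu19}, and on linear $S^p$-bundles, $p\geq2$, over manifolds with core metrics \cite{Bu20,Re23,Re24}. The most general lifting result is due to Reiser. We call two metrics of positive Ricci curvature \emph{isotopic} if they are joined by a path of such metrics.

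\begin{theorem}[{\cite[Theorem A]{Re24}}]\label{T:Reiser}
Let $E\to B^q$ be a bundle of closed manifolds with fibre $F^p$, where $q\geq3$ and $p\geq2$, whose structure group preserves a metric $\hat g$ of positive Ricci curvature on $F$. If $B$ admits a core metric and $\hat g$ is isotopic to a core metric, then $E$ admits a core metric.
\end{theorem}

Both hypotheses are hard to verify, and the first one excludes every base without positive scalar curvature. Our main result is that each of them can be traded for a condition on the dimension.

\begin{theoremAlph}\label{T:A}
Let $B^q$ and $F^p$ be closed, simply-connected manifolds with $q\geq 3$ and $p\geq 2$. Let $E\to B$ be a bundle with fibre $F$ whose structure group preserves a metric $\hat g$ of positive Ricci curvature. Suppose that
\begin{enumerate}
\item $B$ admits a core metric, \emph{or} $q\neq4$ and $p\geq p_0(B)$;
\item $\hat g$ is isotopic to a core metric, \emph{or} $q\geq q_0(F,\hat g)$.
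\end{enumerate}
Then $E$ admits a core metric. Here $p_0(B)$ is a finite constant depending only on $B$, and $q_0(F,\hat g)$ is a finite constant depending only on $(F,\hat g)$.
\end{theoremAlph}

Theorem \ref{T:Reiser} is the case where the first alternative holds in both (1) and (2). Simple connectivity of $B$ is necessary, and so is that of $F$ if the bundle is trivial. The second alternative in (1) makes no geometric assumption on $B$. For instance, $B\times F$ has a core metric whenever $B$ is simply-connected with $q\ne 4$ and $F$ is any manifold of large dimension with a core metric. The second alternative in (2) applies, for example, to principal bundles with a fixed compact, simply-connected group over all manifolds of large dimension that have core metrics.

For sphere bundles we obtain a bound that depends only on the dimension of the base, and the case $q=4$ is included.

\begin{theoremAlph}\label{T:B}
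Let $B^q$, $q\geq 2$, be a closed, simply-connected manifold. Then the total space of every linear $S^p$-bundle over $B$ with $p\geq 2q-1$ admits a core metric.
\end{theoremAlph}

Thus $X\times S^7$ has a core metric for every closed, simply-connected $4$-manifold $X$, such as the K3 surface. To our knowledge, even the existence of a metric of positive Ricci curvature in Theorem \ref{T:B} is new.

The proofs use the Bakry--\'Emery tensors
\[ \Ric_m=\Ric+\Hess f-\tfrac1m\, df\otimes df,\qquad m\in(0,\infty], \]
of a \emph{weighted metric} $(g,f)$, that is, of a metric $g$ together with a smooth function $f$. Lott \cite{Lo03} observed that $\Ric_m>0$ on a closed manifold $B$ gives positive Ricci curvature on $B\times S^p$ for $p\geq\max\{m,2\}$. Following Reiser--Tripaldi \cite{RT24}, a \emph{weighted core metric} is a weighted metric with $\Ric_m>0$ that contains a unit hemisphere on which $f$ is constant. They proved that closed, simply-connected spin $5$-manifolds admit $\Ric_\infty>0$. More recently, Li \cite{Li26} constructed weighted core metrics on all homotopy spheres of dimension at least seven. We extend both results as follows.

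\begin{theoremAlph}\label{T:C}
Every closed, simply-connected manifold of dimension $n\geq2$, $n\neq 4$, admits a weighted core metric with $\Ric_\infty>0$.
\end{theoremAlph}

We record two further consequences of the method. The first says that, after multiplication by a sphere, the fundamental group is the only obstruction. The second says that positive Ricci curvature puts no restriction on simply-connected homotopy types in low degrees.

\begin{corollaryAlph}\label{C:D}
Let $B$ be a closed, connected manifold. For all sufficiently large $p$, the product $B\times S^p$ admits a metric of positive Ricci curvature if and only if $\pi_1(B)$ is finite, and it admits a core metric if and only if $\pi_1(B)$ is trivial.
\end{corollaryAlph}

\begin{corollaryAlph}\label{C:E}
Let $K$ be a simply-connected finite simplicial complex of dimension $d\geq2$. For every $n\geq 2d+4$ there is a closed $n$-manifold with a core metric that has $K$ as a homotopy retract.
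\end{corollaryAlph}

The statement one would most like is Theorem \ref{T:A} with no lower bounds on $p$ and $q$. We do not prove this. The constants $p_0$ and $q_0$ are not explicit, we do not know whether $p_0(B)$ is bounded in terms of $q$, and the case $q=4$ of Theorem \ref{T:C} remains open. Some bound on $p$ is inherent in our proof of Theorem \ref{T:A}, since a spin manifold with non-zero $\alpha$-invariant does not admit $\Ric_m>0$ for $m<4$ \cite[Proposition A.2]{RT24}.

The main idea is to work with compact weighted manifolds whose boundary is convex, while imposing nothing on the weighted mean curvature or on the intrinsic geometry of the boundary. We show that a handle of index at least $3$ can be \emph{removed} from such a manifold without changing $m$, and that such a handle can be \emph{attached} if $m=\infty$. Neither operation needs a geometric hypothesis on the handle, in contrast to the surgery theorems in \cite{SY91,Re23,RT24}. Handle theory can then be applied much as Gromov and Lawson \cite{GL80} applied it to scalar curvature. Finally, the weight is realised as the volume of a small fibre.

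Several ingredients come from earlier work. The removal of a handle begins with a time change in the sense of \cite{St14,HS19}; local modifications of a weighted manifold near a point appear in \cite{HNW23,RT24}. The attachment combines the expanding collars and caps of \cite{Li26} with the idea, from \cite[Section 3]{Re24}, of cutting a cone along a convex hypersurface. The last step in the construction of every core metric below is Reiser's Theorem \ref{T:fill}, which we use without reproving it.

Section \ref{S:prel} collects curvature formulas and gluing results. The two handle operations and Theorem \ref{T:C} are in Section \ref{S:blocks}. In Section \ref{S:core} we pass to total spaces and prove Theorem \ref{T:A}. Theorem \ref{T:B} and the corollaries follow in Section \ref{S:app}.

\section{Preliminaries}\label{S:prel}

Manifolds are smooth, and they are compact and connected unless the context says otherwise. On the boundary we use the outward unit normal $\nu$ and set $\II(u,v)=g(\nabla_u\nu,v)$ and $H^f=\operatorname{tr}\II-\nu(f)$. The boundary is \emph{convex} if $\II>0$. The unit round metric on $S^l$ is written $ds_l^2$.

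\subsection{Weighted metrics}

\begin{definition}
A weighted metric on $W$ is \emph{$m$-admissible} if $\Ric_m>0$ and the boundary, which may be empty, is convex. It is an \emph{$m$-core metric} if, in addition, the interior of $W$ contains an isometric copy of a unit hemisphere of full dimension on which $f$ is constant.
\end{definition}

A core metric with $f=0$ is an $m$-core metric for all $m$. The condition $\Ric_m>0$ is unaffected by scaling $g$ and by adding constants to $f$, and it persists when $m$ is increased. By compactness, $\Ric_\infty>0$ implies $\Ric_m>0$ for all large $m$.

For a metric $dt^2+h_t$, the slices have second fundamental form $\frac12h_t'$ with respect to $\partial_t$, and
\begin{equation}\label{E:hess}
\Hess\,\phi(t)=\phi''dt^2+\tfrac12\phi'h_t'.
\end{equation}
Consider $dt^2+a(t)^2g_1+b(t)^2g_2$, with factors of dimensions $l$ and $s$, and $f=f(t)$. Then the mixed components of $\Ric_m$ vanish, and for a $g_1$-unit vector $X$ we have
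\begin{equation}\label{E:warp}
\begin{aligned}
\Ric_m(\partial_t,\partial_t)&=-l\frac{a''}{a}-s\frac{b''}{b}+f''-\frac{f'^2}{m},\\
\Ric_m(\tfrac Xa,\tfrac Xa)&=-\frac{a''}{a}+\frac{\Ric^{g_1}(X,X)-(l-1)a'^2}{a^2}-s\frac{a'b'}{ab}+f'\frac{a'}{a}.
\end{aligned}
\end{equation}
The formula for the second factor is symmetric. For a conformal change $\tilde g=e^{2u}g$ in dimension $n$ we have
\begin{equation}\label{E:conf}
\begin{aligned}
\widetilde{\Ric}&=\Ric-(n-2)(\Hess\, u-du\otimes du)-(\Delta u+(n-2)|du|^2)g,\\
\widetilde{\Hess}\,\phi&=\Hess\,\phi-du\otimes d\phi-d\phi\otimes du+\langle du,d\phi\rangle g,\\
\widetilde{\II}&=e^u(\II+\nu(u)g).
\end{aligned}
\end{equation}

\begin{remark}\label{R:strict}
If $\Ric_m>0$ and $\II\geq0$, then the boundary can be made convex without changing its induced metric. Indeed, take a $C^2$-small function $u$, supported near the boundary, with $u=0$ and $\nu(u)>0$ on the boundary, and replace $g$ by $e^{2u}g$.
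\end{remark}

\subsection{Gluing}

\begin{theorem}[{\cite{Pe97}, \cite[Theorem A]{RT24}}]\label{T:glue}
Let two manifolds be glued by an isometry between closed boundary components along which $\II_1+\II_2\geq0$.
\begin{enumerate}
\item If both have $\Ric>0$, then so does the glued manifold.
\item If both are weighted with $\Ric_m>0$, the weight functions agree on the common boundary, and $H^{f_1}+H^{f_2}\geq0$ there, then the glued manifold has a weighted metric with $\Ric_m>0$.
\end{enumerate}
In both cases nothing is changed outside an arbitrarily small neighbourhood of the gluing hypersurface.
\end{theorem}

The next lemma adjusts a convex boundary. Its second part is a variant of \cite[Lemma 3.1]{Li26}.

\begin{lemma}\label{L:collar}
Let $(W^n,g,f)$ be $m$-admissible, and let $\Sigma$ be a boundary component with induced metric $\gamma_0$. By attaching a collar to $\Sigma$ and keeping $\Ric_m>0$, we can achieve either of the following.
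\begin{enumerate}
\item Near the new boundary component, the metric is $dt^2+(1-Ct^2)\gamma$, $t\leq0$, for a constant $C$ and a metric $\gamma$ on $\Sigma$.
\item If $m=\infty$, and a metric $\gamma_1>\gamma_0$ and $\kappa>0$ are given, then the new boundary component has induced metric $\gamma_1$ and $\II\geq\kappa\gamma_1$, and $f$ and $\nu(f)$ are constant on it.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix $\Lambda$ with $H^f+\Lambda>0$ on $\Sigma$. On $[-\varepsilon,0]\times\Sigma$ consider the metric $dt^2+(1-Ct^2)\gamma_0$ and the weight function $f|_\Sigma+\Lambda(t+\varepsilon)$. At $t=0$, the tensor $\Ric_m$ is the sum of $C((n-1)dt^2+\gamma_0)$ and terms independent of $C$ and $\varepsilon$. Choose $C$ so that it is positive there. For small $\varepsilon$ it is then positive on the whole collar, and at $t=-\varepsilon$ we have $\II=O(\varepsilon)$ and $H^f=\Lambda+O(\varepsilon)$. After multiplying the metric by $(1-C\varepsilon^2)^{-1}$, we can apply Theorem \ref{T:glue}.

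(2) On $[0,1]\times\Sigma$ take $dt^2+h_t$ with $h_t=\gamma_0+\phi(t)(\gamma_1-\gamma_0)$, where $\phi(0)=0$, $\phi(1)=1$ and $\phi'>0$. Choose $\phi'(0)$ so small that $\frac12h_0'\leq\II_\Sigma$, and $\phi'(1)$ so large that $\frac12h_1'\geq\kappa\gamma_1$. Use the weight function $\chi(t)f|_\Sigma+\Lambda(t+t^2)$, where $\chi=1$ near $0$ and $\chi=0$ near $1$. By \eqref{E:hess}, the Hessian of $t+t^2$ is positive definite, so $\Ric_\infty>0$ for large $\Lambda$. The weighted mean curvature at $t=0$ tends to $+\infty$ with $\Lambda$, so Theorem \ref{T:glue} applies.
\end{proof}

The following cap is essentially \cite[Lemma 4.1]{Li26}. We include a short proof.

\begin{lemma}\label{L:cap}
For $k\geq3$ and any $\Lambda$, there is an $\infty$-admissible weighted metric on $D^k$ whose boundary is the unit round sphere, with $f$ constant and $H^f\geq\Lambda$ on the boundary.
\end{lemma}

\begin{proof}
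Put $l=k-1\geq2$, and consider $dt^2+t\,ds_l^2$ with $f=-t/4$ on $[1,T]\times S^l$. By \eqref{E:warp}, the eigenvalues of $\Ric_\infty$ are $\frac{l}{4t^2}$ and $\frac1t(l-\frac98-\frac{l-2}{4t})$, which are positive. At $t=1$ the principal curvatures are $-\frac12$ and $H^f=-\frac l2-\frac14$. Theorem \ref{T:glue} allows us to glue in a geodesic ball of a round sphere, with constant weight, whose boundary has radius $1$ and principal curvatures $\frac34$. At $t=T$ the boundary is convex and $H^f>\frac14$. After rescaling it to radius $1$ we have $H^f>\frac14\sqrt T$.
\end{proof}

Finally, we quote the case of a trivial disc bundle of \cite[Theorem 4.1]{Re24}, in the form given by the remark following it there and by Remark \ref{R:strict}.

\begin{theorem}[Reiser]\label{T:fill}
Let $q\geq3$, and let $(F,\hat g)$ be a closed manifold of dimension at least $2$ such that $\hat g$ is isotopic to a core metric. Let $N$ have positive Ricci curvature and boundary $S^{q-1}\times F$, with $\II\geq0$ and induced metric $a^2ds_{q-1}^2+b^2\hat g$ for constants $a,b>0$. Then $N\cup(D^q\times F)$ admits a core metric.
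\end{theorem}

In particular, we have the following criterion.
\begin{equation}\label{E:crit}
\parbox{0.85\textwidth}{A closed manifold with $\Ric>0$ admits a core metric if it contains, as a domain, the Riemannian product of a unit hemisphere of dimension at least $3$ and a round sphere of dimension at least $2$.}
\end{equation}

\subsection{Warped metrics on fibre bundles}

Let $\pi\colon E\to M$ be a bundle whose structure group preserves a metric $\hat g$ on the fibre $F^p$. We may take this group to be the isometry group of $\hat g$. A principal connection splits $TE$ into horizontal and vertical parts. For a metric $g$ and a function $w>0$ on $M$, and for $\delta>0$, we put
\[ g_\delta=\pi^*g+\delta^2w^2\hat g. \]
Error terms are measured with respect to $g_\delta$, as $\delta\to0$. The following lemma is standard; compare \cite{Lo03} and \cite[Appendix A]{RT24}.

\begin{lemma}\label{L:bundle}
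The horizontal, mixed and vertical parts of the Ricci tensor of $g_\delta$ are, respectively,
\[ \Ric^g-p\,\frac{\Hess\, w}{w}+O(\delta),\qquad O(\delta),\qquad \Ric^{\hat g}+O(1). \]
In particular, if $(g,f)$ has $\Ric_p>0$, $\Ric^{\hat g}>0$ and $w=e^{-f/p}$, then $g_\delta$ has positive Ricci curvature for all small $\delta$. The second fundamental form of $\pi^{-1}(\partial M)$ has horizontal part $\II_{\partial M}$ and vertical part $\frac{\nu(w)}{w}g_\delta$. Its mixed part is $O(\delta)$, and it vanishes for a product connection.
\end{lemma}

\begin{proof}
The metric $w^{-2}g_\delta=\pi^*(w^{-2}g)+\delta^2\hat g$ has totally geodesic fibres, and its $A$-tensor has norm $O(\delta)$. By \cite[9.70]{Be87}, its Ricci tensor is $\pi^*\Ric^{w^{-2}g}+\Ric^{\hat g}+O(\delta)$. Hessians of functions on $M$, and the second fundamental form of $\partial M$, lift to $E$ up to mixed terms given by the $A$-tensor. Hence \eqref{E:conf} gives the formulas for a warped product, up to $O(\delta)$. For the second claim, note that $\Ric^g-p\,\Hess\, w/w=\Ric_p$, and that $\Ric^{\hat g}\geq c\delta^{-2}g_\delta$ on vertical vectors for some $c>0$.
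\end{proof}

\subsection{Handle decompositions}

\begin{theorem}[{Wall \cite[Theorem 3]{Wa71}}]\label{T:Wall}
Let $C^n$ be compact and connected, and let $V$ be a non-empty union of boundary components. If $(C,V)$ is $r$-connected with $r\leq n-4$, then $C$ is obtained from $V\times[0,1]$ by attaching handles of index at least $r+1$.
\end{theorem}

\section{Construction of the building blocks}\label{S:blocks}

Throughout this section, $W'$ is obtained from $W^n$ by attaching a handle of index $k\geq3$, and $s=n-k$.

\subsection{Removing a handle}

\begin{proposition}\label{P:remove}
Let $m\in(0,\infty)$. If $W'$ has an $m$-admissible weighted metric, then so does $W$. The same holds for $m$-core metrics.
\end{proposition}

We will delete a thin tube around the co-core of the handle. The boundary of such a tube is strongly concave, and the task is to reverse this. The first step is the time change $\tilde g=e^{2u}g$, $\tilde f=f+(n-2)u$. The terms involving $\Hess\,u$ cancel in \eqref{E:conf}, and we obtain
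\begin{equation}\label{E:time}
\widetilde{\Ric}_m=\Ric_m-(\Delta u-\langle df,du\rangle)g-c\,du\otimes du-\left(1+\tfrac{n-2}{m}\right)(du\otimes df+df\otimes du),
\end{equation}
where $c=(n-2)(1+\frac{n-2}{m})$. Fix $\beta>0$ with $c\beta\leq\frac14$; in particular $\beta<1$.

On $\R^s\times(\R^k\setminus\{0\})$, with coordinates $(x,y)$ and $\rho=|y|$, put
\[ g_*=\rho^{-2\beta}(dx^2+dy^2),\qquad f_*=-(n-2)\beta\log\rho. \]
By \eqref{E:time}, this weighted metric satisfies $\Ric_m\geq\beta(k-2-c\beta)\rho^{-2}(dx^2+dy^2)>0$. We first solve the problem for this model.

\begin{lemma}\label{L:model}
There are $\rho_1\in(0,1)$ and a metric
\[ g_{\mathrm{mod}}=P(\rho)^2dx^2+\rho^{-2\beta}d\rho^2+Q(\rho)^2ds_{k-1}^2 \]
on $\{\rho\geq\rho_1\}$ such that $g_{\mathrm{mod}}=g_*$ for $\rho\geq1$, the pair $(g_{\mathrm{mod}},f_*)$ has $\Ric_m>0$, and $P'(\rho_1)<0$ and $Q'(\rho_1)<0$.
\end{lemma}

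\begin{proof}
Put $l=k-1$, $t=\rho^{1-\beta}/(1-\beta)$, $\tau=\beta/(1-\beta)$ and $\mu=(n-2)\tau$. Then $f_*=-\mu\log t$ up to a constant, and we look for a metric $dt^2+a(t)^2ds_l^2+b(t)^2dx^2$. We prescribe $a$ and $b$ through
\[ \alpha=\frac{ta'}{a},\qquad \eta=-\frac{tb'}{b}. \]
We regard these as functions of $\sigma=-\log t$, which increases as we move inwards, and denote $\sigma$-derivatives by dots. With $h=l\alpha-s\eta+\mu$, formula \eqref{E:warp} shows that the eigenvalues of $t^2\Ric_m$ along $\partial_t$, $S^l$ and $\R^s$ are
\begin{align*}
R_0&=l(\dot\alpha+\alpha-\alpha^2)-s(\dot\eta+\eta+\eta^2)+\mu-\frac{\mu^2}{m},\\
R_1&=(l-1)\frac{t^2}{a^2}+\dot\alpha-\alpha(h-1),\\
R_2&=\eta(h-1)-\dot\eta.
\end{align*}
If $s=0$, then $R_2$ is to be ignored. For $g_*$ we have $\alpha=1$, $\eta=\tau$ and $t/a=(1-\beta)^{-1}$, so the eigenvalues are positive constants. Let $\kappa$ denote the value of $R_0$ for $g_*$.

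For a small $\varepsilon>0$, our functions will always satisfy
\[ -\varepsilon\leq\alpha\leq1+\varepsilon,\qquad|\dot\alpha|\leq\varepsilon,\qquad0<\eta\leq\tau,\qquad\dot\eta\leq0. \]
Then $R_0\geq\kappa+l(\dot\alpha+\alpha-\alpha^2)$, which is positive for small $\varepsilon$. Also $h\geq l\alpha+(k-2)\tau$. So for small $\varepsilon$ we have $h>0$ throughout, and $h>1$ wherever $\alpha\geq1$.

Starting from $g_*$ at some $\rho<1$, we keep $\eta=\tau$, raise $\alpha$ monotonically to $1+\varepsilon$, and hold it there on a $\sigma$-interval of length $L$. On this part $R_2=\tau(h-1)>0$. The derivative of $\log(t/a)$ is $\alpha-1\geq0$. Hence $R_1$ is at least its initial value minus $O(\varepsilon)$, uniformly in $L$, and we fix $\varepsilon$ so that this is positive. At the end of this part, $t/a\geq e^{\varepsilon L}$.

We continue on an interval whose length does not depend on $L$. First, with $\alpha=1+\varepsilon$, we move $\dot\eta/\eta$ monotonically from $0$ to $-1$. Here $R_2\geq\eta(h-1)>0$. Then, with $\dot\eta=-\eta$, we lower $\alpha$ to $-\varepsilon$. Here $R_2=\eta h>0$. On this last interval, the term $\dot\alpha-\alpha(h-1)$ and the change in $\log(t/a)$ are bounded independently of $L$. Since $l\geq2$, we get $R_1>0$ for large $L$. At the end, $\alpha<0$ and $\eta>0$, which means that $a'<0$ and $b'<0$.
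\end{proof}

\begin{proof}[Proof of Proposition \ref{P:remove}]
Let $S\cong D^s$ be the co-core of the handle. Then $W$ is diffeomorphic to the complement in $W'$ of an open tubular neighbourhood of $S$, with corners rounded. After an isotopy, $S$ avoids the hemisphere, if one is given. All changes below take place near $S\cup\partial W'$.

\emph{Step 1: Coordinates.} Apply Lemma \ref{L:collar}(1) to all boundary components. Then $g$ extends smoothly to the double of $W'$, and the reflection is an isometry. Isotope $S$ so that it is a product near the boundary, and choose an orthonormal frame of its normal bundle that extends symmetrically to the double. The normal exponential map identifies a neighbourhood of $S$ with $S\times\{y\in\R^k:|y|\leq r_0\}$, and $r=|y|$ is the distance from $S$. The product metric $g_0=g|_S+dy^2$ agrees with $g$ at the points of $S$. The metrics built in Steps 2 and 3 extend symmetrically to the double, so $\partial W'$ remains totally geodesic for them.

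\emph{Step 2: Time change.} Let $u=u(r)$, and suppose that $\psi=-ru'$ is non-negative. Since $\Delta r=\frac{k-1}{r}+O(1)$, formula \eqref{E:time} gives
\[ \widetilde{\Ric}_m\geq\Ric_m+r^{-2}\bigl(r\psi'+(k-2-c\psi-Cr)\psi\bigr)g, \]
with a constant $C$ that does not depend on $u$. Shrink $r_0$ so that $Cr_0\leq\frac14$. If $\psi\leq\beta$, then the expression in the large parentheses is at least $r\psi'+\frac12\psi$.

On $[\frac{r_0}2,r_0]$, choose $\psi$ to vanish near $r_0$, to be a positive constant near $\frac{r_0}2$, and to be so $C^1$-small that $\widetilde{\Ric}_m>0$ there. Extend it to $(0,\frac{r_0}{2}]$ so that
\[ 0<\psi\leq\beta,\qquad r\psi'\geq-\tfrac14\psi,\qquad \psi=\beta\ \text{ near }0. \]
This is possible because the second condition only bounds the derivative of $\log\psi$ with respect to $\log r$. Normalise $u$ to vanish for $r\geq r_0$. Then $(\tilde g,\tilde f)$ has $\Ric_m>0$ on $W'\setminus S$, and near $S$ we have $u=u_0-\beta\log r$ for a constant $u_0$.

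\emph{Step 3: Inserting the model.} For small $\lambda>0$, put $\rho=r/\lambda$ and
\[ \bar g_\lambda=e^{2u_0}\lambda^{2-2\beta}\bigl(P(\rho)^2\lambda^{-2}g|_S+\rho^{-2\beta}d\rho^2+Q(\rho)^2ds_{k-1}^2\bigr). \]
For $\rho\geq1$ this equals $e^{2u_0}r^{-2\beta}g_0$. Let $\chi(\rho)$ be a fixed cut-off function with $\chi=0$ for $\rho\leq1$ and $\chi=1$ for $\rho\geq2$. On $W_\lambda=W'\setminus\{r<\lambda\rho_1\}$ consider the metric
\[ g_\lambda=\chi\tilde g+(1-\chi)\bar g_\lambda \]
and the weight function $\tilde f$.

Given $x_0\in S$, take normal coordinates at $x_0$ on the double of $S$, together with $y$, and divide all coordinates by $\lambda$. As $\lambda\to0$, both $\lambda^{-2}g$ and $\lambda^{-2}g_0$ converge to $dx^2+dy^2$, and $f-f(x_0)$ converges to $0$. The convergence is in $C^2$ on bounded sets and is uniform in $x_0$. Hence, on $\{\rho_1\leq\rho\leq2\}$, the metrics $e^{-2u_0}\lambda^{2\beta-2}g_\lambda$ converge to $g_{\mathrm{mod}}$, and $\tilde f$ converges to $f_*$ up to additive constants. By Lemma \ref{L:model}, $(g_\lambda,\tilde f)$ has $\Ric_m>0$ on $W_\lambda$ for small $\lambda$. The face $\{r=\lambda\rho_1\}$ is convex, because its outward normal points towards decreasing $r$ and $P'(\rho_1),Q'(\rho_1)<0$.

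\emph{Step 4: Rounding the corner.} The part of $\partial W_\lambda$ lying in $\partial W'$ is totally geodesic. A small conformal change as in Remark \ref{R:strict} makes it convex and keeps the other face convex. If $s=0$, we are done.

Otherwise, choose defining functions $\phi_1,\phi_2\leq0$ for the two faces. Replacing $\phi_i$ by $e^{A\phi_i}-1$ with $A$ large, we may assume that $\Hess\,\phi_i>0$ near the respective face. Let $\theta$ be a smooth convex function with $\theta(z)=|z|$ for $|z|\geq\varepsilon$, and put
\[ \phi=\tfrac12\bigl(\phi_1+\phi_2+\theta(\phi_1-\phi_2)\bigr). \]
Then $d\phi$ is a convex combination of $d\phi_1$ and $d\phi_2$, and $\Hess\,\phi$ is at least the same convex combination of their Hessians. For small $\varepsilon$, the domain $\{\phi\leq0\}$ is therefore $W_\lambda$ with its corner rounded, and its boundary is smooth and convex.
\end{proof}

\subsection{Attaching a handle}

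\begin{proposition}\label{P:attach}
If $W$ has an $\infty$-core metric, then so does $W'$.
\end{proposition}

\begin{proof}
Let $\varphi\colon S^{k-1}\times D^s\hookrightarrow\Sigma$ be the attaching map, where $\Sigma$ is a component of $\partial W$. If $s=0$, we use Lemma \ref{L:collar}(2) to make $\Sigma$ a large round sphere with constant weight, and glue in a rescaled cap from Lemma \ref{L:cap}. So assume that $s\geq1$.

\emph{Step 1: An expanding cylinder.} Identify $D^s$ with the geodesic ball of radius $\frac{3\pi}4$ about $e_0=(1,0,\dots,0)$ in $S^s\subseteq\R^{s+1}$. Let $\Omega$ be the concentric closed ball of radius $\frac{2\pi}3$. Choose a function $\chi\colon D^s\to[0,1]$ that vanishes exactly on $\Omega$ and equals $1$ near $\partial D^s$, and a metric $\gamma$ on $\Sigma$ with $\varphi^*\gamma=ds_{k-1}^2+ds_s^2$. For $t\in[1,5]$ define
\[ \gamma_t=\begin{cases}\bigl(1+(t^2-1)\chi\bigr)ds_{k-1}^2+t^2ds_s^2&\text{on the image of }\varphi,\\ t^2\gamma&\text{elsewhere.}\end{cases} \]
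Equip $[1,5]\times\Sigma$ with the metric $G=dt^2+\gamma_t$ and the weight function $\frac12\Lambda t^2$. Over $S^{k-1}\times\Omega$, the metric $G$ is the product of the unit sphere $S^{k-1}$ and a region of Euclidean space $\R^{s+1}$, written in polar coordinates.

By \eqref{E:hess}, $\Hess(\frac12t^2)=dt^2+\frac t2\gamma_t'$ is positive semi-definite. Its null vectors are the vectors tangent to $S^{k-1}$ at points over $S^{k-1}\times\Omega$. On the unit null vectors, the Ricci curvature of $G$ is $k-2>0$. By compactness of the unit tangent bundle, $\Ric_\infty>0$ for all large $\Lambda$.

\emph{Step 2: A convex domain with a cylindrical end.} Write the points of $\R^{s+1}$ as $(x_0,x)\in\R\times\R^s$. Choose a concave function $\zeta$ on $[-2,3]$, smooth on $(-2,3]$, which equals $\sqrt{4-x_0^2}$ on $[-2,-\frac12]$ and equals a constant $\zeta_0$ on $[\frac12,3]$. The body
\[ Z=\{(x_0,x):-2\leq x_0\leq3,\ |x|\leq\zeta(x_0)\} \]
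is convex and lies between the balls of radii $\frac32$ and $5$ about the origin. In all directions from the origin that lie near $\partial\Omega$ or outside $\Omega$, it agrees with the ball of radius $2$.

Let $Y\subseteq[1,5]\times\Sigma$ be the domain given by $(x_0,x)\in Z$ over $S^{k-1}\times\Omega$, and by $t\leq2$ elsewhere. Its boundary consists of $\{1\}\times\Sigma$, the face $\{x_0=3\}=S^{k-1}\times D^s(\zeta_0)$, and a smooth remaining face. The last one has $\II\geq0$, since $Z$ is convex and $\gamma_t'\geq0$.

\emph{Step 3: The handle.} Near $\{x_0=3\}$, the weighted manifold $Y$ is the product of
\[ \bigl([2,3]\times S^{k-1},\ dx_0^2+ds_{k-1}^2,\ \tfrac12\Lambda x_0^2\bigr)\quad\text{and}\quad\bigl(D^s(\zeta_0),\ dx^2,\ \tfrac12\Lambda|x|^2\bigr). \]
Both factors have $\Ric_\infty>0$. At $x_0=3$, the first factor has $\II=0$ and $H^f=-3\Lambda$. By Lemma \ref{L:cap} and Theorem \ref{T:glue}, we can close off this end with a disc $D^k$. Taking the product with the second factor attaches $D^k\times D^s$ to $Y$. The resulting weighted manifold $Y'$ has $\Ric_\infty>0$ and no corners, and $\II\geq0$ on its boundary apart from $\{1\}\times\Sigma$. Radial projection identifies the attaching region with $\varphi(S^{k-1}\times D')$ for a concentric ball $D'\subseteq D^s$. Hence $W\cup_\Sigma Y'$ is diffeomorphic to $W'$.

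\emph{Step 4: Gluing.} Choose $L$ with $L^2\gamma>g|_\Sigma$, and multiply the metric of $Y'$ by $L^2$. The second fundamental form of $\{1\}\times\Sigma$ does not depend on $\Lambda$. By Lemma \ref{L:collar}(2), we can therefore arrange, before choosing $\Lambda$, that $\Sigma\subseteq\partial W$ has induced metric $L^2\gamma$ and constant weight, and that the sum of the two second fundamental forms is non-negative. The weighted mean curvature of $\{1\}\times\Sigma\subseteq\partial Y'$ tends to $+\infty$ with $\Lambda$. So Theorem \ref{T:glue} applies for large $\Lambda$, after adding a constant to the weight function. Remark \ref{R:strict} then makes the boundary convex. The hemisphere in $W$ has not been changed.
\end{proof}

\subsection{Proof of Theorem \ref{T:C}}

We prove a version that allows boundary. Theorem \ref{T:C} follows from it, because closed, simply-connected manifolds of dimensions $2$ and $3$ are spheres.

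\begin{theorem}\label{T:Cbdry}
Every compact, simply-connected manifold $W$ of dimension $n\geq5$, with or without boundary, has an $\infty$-core metric.
\end{theorem}

\begin{proof}
Apply Theorem \ref{T:Wall} with $r=1$ to the complement of an open disc in $W$. This gives a handle decomposition of $W$ with a single $0$-handle and no $1$-handles. Let $T$ be the union of the handles of index at most $2$. The attaching circles of the $2$-handles form an unlink in $S^{n-1}$, since $n-1\geq4$. Thus $T$ is a disc or a boundary connected sum of linear $D^{n-2}$-bundles over $S^2$.

The double of $T$ is then $S^n$ or a connected sum of linear $S^{n-2}$-bundles over $S^2$. It has a core metric by \cite[Theorem B]{Re24} and \cite[Corollary 3.18]{Bu20a}. The double is obtained from $T$ by attaching handles of indices $n-2\geq3$ and $n$. Removing them one at a time by Proposition \ref{P:remove}, we obtain a $1$-core metric on $T$, which is in particular an $\infty$-core metric. The remaining handles of $W$ have index at least $3$, and we attach them by Proposition \ref{P:attach}.
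\end{proof}

\section{Core metrics on total spaces}\label{S:core}

For a Euclidean vector bundle $\xi$, we write $S(\xi)$ and $D(\xi)$ for its sphere bundle and its disc bundle.

\subsection{Closing off a convex boundary}

Over a convex boundary, a small spherical fibre can be collapsed. No condition on the intrinsic curvature of the boundary, or on the weight, is needed.

\begin{proposition}\label{P:close}
Let $m\geq2$ be an integer, let $(W,g,f)$ be $m$-admissible, and let $\Sigma$ be a union of boundary components. Let $\xi$ be a vector bundle of rank $m+1$ over $W$ with a metric connection, and put $w=e^{-f/m}$. For all small $\delta$, the manifold $S(\xi)\cup D(\xi|_\Sigma)$ has a metric of positive Ricci curvature that agrees with $g_\delta=\pi^*g+\delta^2w^2ds_m^2$ outside an arbitrarily small neighbourhood of $D(\xi|_\Sigma)$.
\end{proposition}

\begin{proof}
By Lemma \ref{L:bundle}, $g_\delta$ has positive Ricci curvature for small $\delta$. Over $\Sigma$, its second fundamental form has horizontal part bounded below by a positive constant, bounded vertical part, and mixed part $O(\delta)$.

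Let $(D,g_D)$ be a geodesic ball in a round $(m+1)$-sphere whose boundary is convex and has radius $1$. Let $h$ be the rotationally symmetric function on $D$ with $\Delta h=-1$ and $h|_{\partial D}=0$. With $\gamma=g|_\Sigma$, we define on $D(\xi|_\Sigma)$
\[ G_\delta=\pi^*\gamma+\delta^2w^2g_D,\qquad u=C\delta^2h. \]
The constant $C$ will be chosen before $\delta$, and the error terms may depend on it.

We have $|du|=O(\delta)$ with respect to $G_\delta$. The function $u$ is constant along horizontal curves. The fibres are umbilic, and the vertical part of $\nabla_VX$ is $X(\log w)V$ for $X$ basic and $V$ vertical. It follows that the horizontal part of $\Hess\,u$ is zero, its mixed part is $O(\delta)$, and its vertical part is the bounded tensor $C\delta^2\Hess^{g_D}h$. In particular, $\Delta u=-Cw^{-2}$.

By Lemma \ref{L:bundle} and \eqref{E:conf}, the Ricci tensor of $e^{2u}G_\delta$ has horizontal part
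\[ \Ric^\gamma-(m+1)\frac{\Hess^\gamma w}{w}+\frac{C}{w^2}\gamma+O(\delta). \]
Its mixed part is $O(\delta)$, and its vertical part is bounded below by a positive multiple of $\delta^{-2}$. So it is positive if we first choose $C$ large and then $\delta$ small.

Since $u$ vanishes on $S(\xi|_\Sigma)$, the metrics $e^{2u}G_\delta$ and $g_\delta$ induce the same metric there. The second fundamental form of this boundary for $G_\delta$ vanishes on horizontal vectors, has no mixed part, and is a positive multiple of $\delta^{-1}$ on vertical vectors. The conformal factor changes it by $O(\delta)$. The sum of the two second fundamental forms is therefore positive for small $\delta$, and Theorem \ref{T:glue} applies.
\end{proof}

\subsection{Removing the isotopy hypothesis}

\begin{proposition}\label{P:fill}
Let $(F^p,\hat g)$, $p\geq2$, be closed and simply-connected, with positive Ricci curvature. There is $q_0=q_0(F,\hat g)$ such that the following holds for all $q\geq q_0$. If $N$ has positive Ricci curvature and boundary $S^{q-1}\times F$, with $\II\geq0$ and induced metric $a_0^2ds_{q-1}^2+b_0^2\hat g$, then $N\cup(D^q\times F)$ admits a core metric.
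\end{proposition}

\begin{proof}
The manifold $W=[0,1]\times F$ has an $\infty$-core metric. For $p\geq4$ this is Theorem \ref{T:Cbdry}. For $p\leq3$, the manifold $W$ is $S^{p+1}$ with two open discs removed, and we use Proposition \ref{P:remove}.

The statement does not change if $\hat g$ is rescaled. So by Lemma \ref{L:collar}(2) we may assume that, on $\{0\}\times F$, the induced metric is $\hat g$, the weight function is $0$, and $\nu(f)$ is a constant $\Lambda$. Choose $\kappa>0$ with $\Ric^{\hat g}\geq\kappa\hat g$. Let $m=q-1$ be so large that
\[ \Ric_m>0\text{ on }W,\qquad m>8p,\qquad m\geq 8\Lambda^2/\kappa. \]
These conditions depend only on $(F,\hat g)$, and they define $q_0$.

Apply Proposition \ref{P:close} to the product bundle with the product connection and $\Sigma=\{1\}\times F$. For each small $\delta$ we obtain a metric of positive Ricci curvature on $D^q\times F$ with the following properties.
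\begin{enumerate}
\item[(a)] The boundary metric is $\delta^2ds_m^2+\hat g$. The second fundamental form has no mixed part, is positive along $F$, and has principal curvatures $-\Lambda/m$ along $S^m$.
\item[(b)] It contains the product of a unit hemisphere of dimension $p+1$ and a round $S^m$.
\end{enumerate}

It remains to adapt $N$ to (a). By Remark \ref{R:strict}, we may assume that $\partial N$ is convex. For large $t_0$, consider the metric $dt^2+a^2ds_m^2+b^2\hat g$ on $[t_0,t_1]\times S^m\times F$, where
\[ a=a_0\left(\frac t{t_0}\right)^{1/2},\qquad b=b_0\left(\frac t{t_0}\right)^2,\qquad t_1=\frac{t_0^2}{b_0}\sqrt{\frac{\kappa}{2m}}. \]
Put $h=\frac m2+2p<m$. By \eqref{E:warp}, the eigenvalues of $t^2\Ric$ along $\partial_t$, $S^m$ and $F$ are at least
\[ \frac m4-2p,\qquad(m-1)\frac{t^2}{a^2}-\frac{h-1}2,\qquad\kappa\frac{t^2}{b^2}-2(h-1). \]
These are positive, because $t/a\geq t_0/a_0\geq1$ and $b/t\leq b(t_1)/t_1=\sqrt{\kappa/(2m)}$. The principal curvatures at $t_0$ are $O(1/t_0)$. So for large $t_0$ we can glue this neck to $N$ by Theorem \ref{T:glue}.

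Now rescale by $b(t_1)^{-1}$. The new boundary metric is $\delta^2ds_m^2+\hat g$, where $\delta=\frac{a_0}{b_0}(t_0/t_1)^{3/2}$ tends to $0$ as $t_0\to\infty$. The principal curvatures are positive along $F$, and along $S^m$ they equal
\[ \frac{b(t_1)}{2t_1}=\sqrt{\frac{\kappa}{8m}}\geq\frac{\Lambda}{m}. \]
By (a) and Theorem \ref{T:glue}, we can glue in $D^q\times F$. By (b) and \eqref{E:crit}, the resulting manifold admits a core metric.
\end{proof}

\subsection{Proof of Theorem \ref{T:A}}

\begin{proof}
If $q\neq4$, Theorem \ref{T:C} gives an $\infty$-core metric on $B$. We let $p_0(B)$ be an integer for which it has $\Ric_{p_0(B)}>0$. Under either alternative in (1), the base therefore has a $p$-core metric $(g,f)$. Let $D^q\subseteq B$ be its hemisphere.

Choose a principal connection that is a product connection over $D^q$, and put $w=e^{-f/p}$. By Lemma \ref{L:bundle}, the metric $g_\delta$ on $E$ has positive Ricci curvature for small $\delta$. Over $D^q$ it is the product of the hemisphere and a multiple of $\hat g$. Hence $N=\pi^{-1}(B\setminus\operatorname{int}D^q)$ has totally geodesic boundary $S^{q-1}\times F$, with induced metric $ds_{q-1}^2+b^2\hat g$ for some $b>0$.

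We have $E=N\cup(D^q\times F)$. This manifold admits a core metric by Theorem \ref{T:fill} under the first alternative in (2), and by Proposition \ref{P:fill} under the second.
\end{proof}

\section{Applications}\label{S:app}

The remaining results use only the removal of handles. Since that operation does not increase $m$, the bounds no longer depend on the number of handles.

\begin{theorem}\label{T:nbhd}
Let $M^n$, $n\geq6$, be a closed manifold of positive Ricci curvature. Let $K\subseteq M$ be a closed submanifold, or a subcomplex of a smooth triangulation, of codimension at least $3$, such that $(M,K)$ is $2$-connected. Let $T$ be a smooth regular neighbourhood of $K$, and let $\xi$ be a vector bundle of rank at least $3$ over $T$. Then $\partial D(\xi)$ admits a metric of positive Ricci curvature. If $M$ admits a core metric, then so does $\partial D(\xi)$.
\end{theorem}

\begin{proof}
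Let $C=M\setminus\operatorname{int}T$. By general position, the inclusions $\partial T\subseteq T$ and $C\subseteq M$ induce isomorphisms on $\pi_1$. By assumption, so does $T\subseteq M$. Excision in the universal cover gives
\[ H_i(\tilde C,\partial\tilde T)\cong H_i(\tilde M,\tilde T)=0\qquad\text{for }i\leq2. \]
So $(C,\partial T)$ is $2$-connected by the relative Hurewicz theorem. By Theorem \ref{T:Wall}, $M$ is obtained from $T$ by attaching handles of index at least $3$.

Let $m=\operatorname{rank}\xi-1\geq2$. Starting from $M$ with $f=0$ and applying Proposition \ref{P:remove} repeatedly, we obtain an $m$-admissible weighted metric on $T$. Proposition \ref{P:close} then gives positive Ricci curvature on $S(\xi)\cup D(\xi|_{\partial T})=\partial D(\xi)$.

If we start from a core metric on $M$, we obtain an $m$-core metric on $T$. We choose the connection on $\xi$ to be a product connection over the hemisphere, and apply \eqref{E:crit}.
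\end{proof}

\subsection{Linear sphere bundles}

Suppose that $K=B^q$ is a submanifold with normal bundle $\nu_B$, and that $\xi$ is pulled back from $B$. Then $\partial D(\xi)\cong S(\nu_B\oplus\xi)$. Moreover, every vector bundle $\eta$ over $B$ with
\begin{equation}\label{E:split}
\operatorname{rank}\eta\geq\operatorname{rank}\nu_B+q
\end{equation}
splits as $\nu_B\oplus\xi$ for some $\xi$. Indeed, the fibres of the bundle of isometric embeddings $\nu_B\to\eta$ are then $(q-1)$-connected Stiefel manifolds, so this bundle has a section.

\begin{proof}[Proof of Theorem \ref{T:B}]
For $q=2$ we have $B=S^2$, and the claim is contained in \cite[Theorem B]{Re24}. For $q\geq3$, embed $B$ in $S^{2q}$ by Whitney's theorem. The codimension is $q\geq3$, and $(S^{2q},B)$ is $2$-connected because $B$ is simply-connected. Write the given bundle as $S(\eta)$, where $\eta$ has rank $p+1\geq2q$. By \eqref{E:split}, we have $\eta\cong\nu_B\oplus\xi$ with $\operatorname{rank}\xi\geq q\geq3$. Now apply Theorem \ref{T:nbhd} to the round sphere $M=S^{2q}$.
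\end{proof}

\begin{remark}
Embeddings of smaller codimension give better bounds. If a simply-connected $B^q$, $q\geq3$, embeds in $S^{q+r}$ with trivial normal bundle and $r\geq3$, then $B\times S^p$ has a core metric for all $p\geq r+2$. For closed, simply-connected hypersurfaces of Euclidean space this gives $p\geq5$, independently of the dimension.
\end{remark}

\subsection{Fundamental groups and homotopy types}

\begin{proof}[Proof of Corollary \ref{C:D}]
The conditions are necessary by the Bonnet--Myers theorem and by \cite{La70}. The existence of a core metric in the simply-connected case is Theorem \ref{T:B}.

Suppose that $\Gamma=\pi_1(B)$ is finite, and embed $\Gamma$ in some $U(a)$. The Stiefel manifold $V=U(a+b)/U(b)$, $b\geq1$, is $2b$-connected, and its normal homogeneous metric has positive Ricci curvature \cite{Na79}. The group $U(a)$ acts on it freely and isometrically from the right. Put $M=V/\Gamma$. For large $b$, obstruction theory and general position give an embedding $B\subseteq M$, of codimension at least $3$, that induces an isomorphism on $\pi_1$. Since $\pi_2(M)=0$, the pair $(M,B)$ is $2$-connected. For large $p$, the trivial bundle of rank $p+1$ splits as $\nu_B\oplus\xi$ with $\operatorname{rank}\xi\geq3$, by \eqref{E:split}. Theorem \ref{T:nbhd} now gives positive Ricci curvature on $B\times S^p$.
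\end{proof}

\begin{proof}[Proof of Corollary \ref{C:E}]
Since $n-2\geq2d+2$, we can embed $K$ as a subcomplex of $S^{n-2}$. The codimension is at least $3$, we have $n-2\geq6$, and $(S^{n-2},K)$ is $2$-connected. Let $T$ be a regular neighbourhood of $K$. By Theorem \ref{T:nbhd}, the $n$-manifold $\partial(T\times D^3)$ admits a core metric. It contains $T\times\{z\}$ for $z\in S^2$, and the projection to $T\simeq K$ is a retraction onto this subspace.
\end{proof}

\begin{thebibliography}{HNW23}

\bibitem[Be87]{Be87} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[Bu19]{Bu19} B.~L. Burdick, \emph{Ricci-positive metrics on connected sums of projective spaces}, Differential Geom. Appl. 62 (2019), 212--233.

\bibitem[Bu20]{Bu20} B.~L. Burdick, \emph{Metrics of positive Ricci curvature on the connected sums of products with arbitrarily many spheres}, Ann. Global Anal. Geom. 58 (2020), 433--476.

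\bibitem[Bu20a]{Bu20a} B.~L. Burdick, \emph{The space of positive Ricci curvature metrics on spin manifolds}, preprint, 2020.

\bibitem[GL80]{GL80} M. Gromov and H.~B. Lawson, \emph{The classification of simply connected manifolds of positive scalar curvature}, Ann. of Math. 111 (1980), 423--434.

\bibitem[HS19]{HS19} B.-X. Han and K.-T. Sturm, \emph{Curvature-dimension conditions for diffusions under time change}, arXiv:1907.05761.

\bibitem[HNW23]{HNW23} E. Hupp, A. Naber and K.-H. Wang, \emph{Lower Ricci curvature and nonexistence of manifold structure}, arXiv:2308.03909.

\bibitem[La70]{La70} H.~B. Lawson, \emph{The unknottedness of minimal embeddings}, Invent. Math. 11 (1970), 183--187.

\bibitem[Li26]{Li26} W.-Q. Li, \emph{Positive Bakry--\'Emery Ricci curvature on homotopy spheres}, arXiv:2608.24394.

\bibitem[Lo03]{Lo03} J. Lott, \emph{Some geometric properties of the Bakry--\'Emery--Ricci tensor}, Comment. Math. Helv. 78 (2003), 865--883.

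\bibitem[Na79]{Na79} J.~C. Nash, \emph{Positive Ricci curvature on fibre bundles}, J. Differential Geom. 14 (1979), 241--254.

\bibitem[Pe97]{Pe97} G. Perelman, \emph{Construction of manifolds of positive Ricci curvature with big volume and large Betti numbers}, in: Comparison Geometry, MSRI Publ. 30, 1997, 157--163.

\bibitem[Re23]{Re23} P. Reiser, \emph{Generalized surgery on Riemannian manifolds of positive Ricci curvature}, arXiv:2103.05517.

\bibitem[Re24]{Re24} P. Reiser, \emph{Positive Ricci curvature on connected sums of fibre bundles}, arXiv:2406.02274.

\bibitem[RT24]{RT24} P. Reiser and F. Tripaldi, \emph{Surgery and positive Bakry--\'Emery Ricci curvature}, arXiv:2410.18859.

\bibitem[SY91]{SY91} J.-P. Sha and D. Yang, \emph{Positive Ricci curvature on the connected sums of $S^n\times S^m$}, J. Differential Geom. 33 (1991), 127--137.

\bibitem[St14]{St14} K.-T. Sturm, \emph{Ricci tensor for diffusion operators and curvature-dimension inequalities under conformal transformations and time changes}, arXiv:1401.0687.

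\bibitem[Wa71]{Wa71} C.~T.~C. Wall, \emph{Geometrical connectivity. I}, J. London Math. Soc. (2) 3 (1971), 597--604.

\end{thebibliography}

\end{document}
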